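\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ther}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\E{\mathbf{E}}
\def\EE{\mathcal{E}}
\def\KK{\mathcal{K}}
\def\MM{\mathcal{M}}
\def\NN{\mathcal{N}}
\def\g{\mathfrak{g}}
\def\su{\mathfrak{su}}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\spinc}{Spin^c}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Eul}{Eul}
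\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator*{\Res}{Res}
\def\pt{\mathrm{pt}}
\def\sw{Seiberg-Witten}

\begin{document}

\title[Topological invariance for homology tori]{Topological invariance of the Seiberg-Witten invariants of homology tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The \sw\ invariants are mainly used to distinguish smooth structures on a topological $4$-manifold, but on a spin manifold their values are partly forced by the topology. Morgan and Szab\'o~\cite{MS} showed that the invariant of the spin structure on a homotopy K3 surface is odd. Ruberman and Strle~\cite{RS} considered \emph{homology tori}, that is, closed smooth spin $4$-manifolds with the integral homology groups of $T^4$. They proved that the invariant of the spin structure has the parity of the \emph{determinant}
\[
\det(X)=|\langle a_1\cup a_2\cup a_3\cup a_4,[X]\rangle| ,
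\]
where the $a_i$ form a basis of $H^1(X;\Z)$. These results were extended by Bauer~\cite{Bauer} and Li~\cite{Li}, and then to all spin structures by Baraglia~\cite{Baraglia}. Over the integers, Lin and Miller Eismeier~\cite{LME} computed the sum of the invariants of a homology torus which contains a non-separating $3$-torus.

The individual invariants of homotopy K3 surfaces vary widely within one homeomorphism type~\cite{FS}. Homology tori also carry a rich supply of invariants. For a product $S^1\times M$ they are the coefficients of the Alexander polynomial $\Delta_M$, by the theorem of Meng and Taubes~\cite{MT}. Ruberman and Strle deduced that their sum is then a square up to sign, and asked for a homology torus, homeomorphic or homotopy equivalent to a product, for which it is not~\cite[\S5]{RS}.

In this paper we show that homology tori behave quite differently from K3 surfaces: if the determinant is nonzero, the topology determines all the invariants as integers. We label a $\spinc$ structure by the class $\kappa=c_1/2\in H^2(X;\Z)$.

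\begin{ther}\label{tori}
Let $X$ be a homology torus with $\det(X)\neq0$, and let $h\colon X'\to X$ be an orientation-preserving homeomorphism from a smooth manifold. Then $\SW_{X'}(h^*\kappa)=\pm\SW_X(\kappa)$ for all $\kappa$, with a sign independent of $\kappa$.
\end{ther}

Likewise, the Meng-Taubes formula does not depend on the smooth structure.

\begin{ther}\label{products}
Let $M$ be a closed oriented $3$-manifold such that $H_1(M;\Z)$ is free of rank at least $2$ and $\Delta_M\ne0$. The \sw\ invariants of every smooth manifold homeomorphic to $S^1\times M$ have generating function $\pm\Delta_M$. If $M$ is aspherical, the same holds for every closed smooth $4$-manifold homotopy equivalent to $S^1\times M$.
\end{ther}

Thus the example sought in~\cite{RS} does not exist in these homeomorphism or homotopy types. Our argument does not cover products with $\Delta_M=0$, or general homology tori of determinant zero.

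Both theorems are cases of a single statement. From now on $X$ is a closed, connected, smooth spin $4$-manifold with Euler characteristic and signature zero, with $H_1(X;\Z)$ torsion free, and with $b^+\ge2$. Then $b_1=b^++1$, the intersection form is hyperbolic, and the \sw\ moduli space of $\kappa$ has formal dimension $\kappa^2$. We write $[w]$ for the line bundle with first Chern class $w$, and call $w$ \emph{coprime} to $N$ if no prime factor of $N$ divides it.

Let $\MM(N,w)$ be the moduli space of projectively anti-self-dual connections, with fixed determinant, on the bundle of rank $N$ with $c_1=w$ and $\ch_2=0$. Its instanton number is $w^2/2N$ and its formal dimension is $2w^2$. If $w$ is coprime to $N$ and $w^2<2N$, then for a generic metric $\MM(N,w)$ is compact and has no reducible points, so a small perturbation gives it a fundamental class~\cite{Kronheimer}. When $w^2=0$ its points are projectively flat, and we denote their signed count by $D_N(w)$. We will use two conditions on $X$.
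\begin{itemize}
\item[(A)] $H^1(X;\C_\chi)=0$ for some character $\chi$ of $H_1(X;\Z)/\text{torsion}$.
\item[(F)] There are finitely many hyperplanes in $H^2(X;\Q)$ such that, for each integral class $w$ outside them with $w^2=0$, we have $D_p(w)\neq0$ for all large primes $p$.
\end{itemize}

\begin{ther}\label{general}
Suppose that $X$ satisfies {\rm(A)} and {\rm(F)}. Let $X'$ be smooth, and let $h\colon X'\to X$ be an orientation-preserving homeomorphism, or more generally the homotopy equivalence defined by an oriented topological $s$-cobordism. Then $\SW_{X'}\circ h^*=\pm\SW_X$.
\end{ther}

The proof relates the \sw\ invariants to the spaces $\MM(N,w)$ with $w$ fixed and $N$ large. The relation comes from the non-abelian monopole cobordism of Pidstrigach-Tyurin and Feehan-Leness~\cite{PT,FL}, studied in higher rank by Zentner~\cite{Zentner}. The usual difficulty with this cobordism is the presence of reducible solutions in the lower strata of its compactification. In section 2 we construct perturbations which remove those with vanishing \sw\ class. In section 3 we show that the remaining classes are pairwise orthogonal. This makes the cobordism compact in large rank, and we obtain a residue formula in section 4. The instantons in that formula have very small curvature, and in section 5 we use this to show that $X$ and $X'$ give the same integrals. In section 6 we solve the residue formula for the \sw\ invariants, and in section 7 we verify (A) and (F) for homology tori and products.

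Connections and spinors are of class $L^6_1$, hence continuous, and gauge transformations are of class $L^6_2$. The metric on $X$ is generic, so that no nonzero rational class is anti-self-dual. Since $b^+\ge2$, we can fix a self-dual harmonic form $\eta$ of unit norm which is not proportional to the self-dual part of any nonzero rational class.

\section{Perturbations of the monopole equations}
Let $W^\pm$ be the spinor bundles of $X$, possibly twisted by a line bundle with a fixed connection. Let $E$ be a hermitian bundle of rank $N\ge2$, and consider connections $A$ on $E$ which induce a fixed connection on $\det E$. We regard $F_A^+$ as a hermitian endomorphism of $W^+\otimes E$, normalized so that $D_A^*D_A-\nabla_A^*\nabla_A-F_A^+$ is a bundle map independent of $A$. For $\Phi\in\Gamma(W^+\otimes E)$, let $\mu(\Phi)$ be the part of $\Phi\Phi^*$ which is trace-free on $W^+$. The symbol $\tr$ and the subscript $0$ denote the trace and the trace-free part on $E$. We study the equations
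\begin{equation}\label{one}
(F_A^+)_0=\mu(\Phi)_0,\qquad D_A\Phi=0,\qquad \zeta^m=0 ,
\end{equation}
modulo unitary automorphisms of $E$ with constant determinant. The variable $\zeta\in\C$ multiplies all counts by a positive integer $m$, to be chosen below. For $N=2$ we also need a system with a connection $B$ on a line bundle $\Lambda$ and a second spinor $\Psi\in\Gamma(W^+\otimes E\otimes\Lambda)$:
\begin{equation}\label{two}
\begin{gathered}
(F_A^+)_0=\mu(\Phi)_0+\mu(\Psi)_0,\qquad F_B^+=\tr\mu(\Psi)+T\eta,\\
D_A\Phi=0,\qquad D_{A\otimes B}\Psi=0,\qquad\zeta^m=0 .
\end{gathered}
\end{equation}
Here $T$ is a constant, and the gauge group includes that of $\Lambda$.

For some $c>0$ we have $|\mu(\Phi)_0|\ge c|\Phi|^2$, and in rank two also
\begin{equation}\label{proper}
|\mu(\Phi)_0+\mu(\Psi)_0|^2+|\tr\mu(\Psi)|^2\ge c(|\Phi|^2+|\Psi|^2)^2 .
\end{equation}
Indeed, for a spinor with singular values $a,b$, the tensor $\mu_0$ is a fixed multiple of $\mathrm{diag}(2ab,2ab,a^2+b^2)$ in suitable oriented frames, and $|\tr\mu|$ is a multiple of $|a^2-b^2|$. If $\Psi\ne0$ and $\tr\mu(\Psi)=0$, then the determinant of $-\mu(\Psi)_0$ has the wrong sign for it to equal $\mu(\Phi)_0$.

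A configuration has \emph{level} $l$ if it lives on the bundle with the rank and determinant of $E$ and with $\ch_2=\ch_2(E)+l$. We consider all levels $l\ge0$ together. A sequence \emph{converges weakly} if its spinors are bounded in every $L^r$, $r<\infty$, and, after bundle isomorphisms, it converges uniformly on compact subsets of the complement of a finite set.

\begin{lemma}\label{compact}
A sequence which solves \eqref{one} or \eqref{two} up to errors bounded in $L^\infty$ has a weakly convergent subsequence of constant level. Either the limit has larger level, or the subsequence is bounded in $L^6_1$ on all of $X$.
\end{lemma}
\begin{proof}
Let $\rho$ be the pointwise norm of the spinors. Pair the weak form of the Weitzenb\"ock formula with $\rho^{2r}$ times the spinors, and absorb the error in the Dirac equation into the gradient terms. The inequalities above give $\int\rho^{2r+4}\le C_r\int(\rho^{2r+2}+\rho^{2r})$. So the spinors and the self-dual curvature are bounded in every $L^r$. The Chern-Weil formula bounds the level and the $L^2$ norm of the curvature. Uhlenbeck's gauge fixing and removable singularity theorems now apply as in~\cite[\S3.2]{Kronheimer}. Only anti-self-dual curvature can concentrate, so any concentration raises the level.
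\end{proof}

The next lemma is a version of Zentner's vanishing theorem for $\U(k)$ monopoles~\cite{Zentner}.

\begin{lemma}\label{large}
On a bundle of rank $k\ge2$, with the determinant connection allowed to vary, consider the equations
\[
F_A^+=\mu(\Phi)_0+\tau(\tr\mu(\Phi)+T\eta),\qquad D_A\Phi=0,
\]
where $\tau>0$, up to errors with a given bound in $L^\infty$. There is no solution if $T$ exceeds a constant independent of $c_2$.
\end{lemma}
\begin{proof}
Put $a=\int\langle\eta,\tr\mu(\Phi)\rangle$, so that $|a|\le C\int|\Phi|^2$. Pairing the trace of the first equation with $\eta$ gives $|a+T|\le C$. The Weitzenb\"ock formula gives
\[
\|\mu(\Phi)_0\|^2+\tau\bigl(\|\tr\mu(\Phi)\|^2+Ta\bigr)\le C\Bigl(1+\int|\Phi|^2\Bigr).
\]
The expression in parentheses on the left is at least $a(a+T)\ge-C|a|$. Hence $\int|\Phi|^4$, $a$ and $T$ are bounded.
\end{proof}

We now define perturbations on all levels at once; they are a variant of the holonomy perturbations in~\cite{Kronheimer}. The \emph{natural sections} of $E$ and $E\otimes\Lambda$ are expressions in the configuration. They are generated from the contractions of $\Phi$ and $\Psi$ with smooth sections of $(W^+)^*$ by three operations:
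\begin{enumerate}
\item linear combination over $C^\infty(X)$;
\item parallel transport along the tracks of an isotopy of $X$;
\item $(s,t,t')\mapsto\langle s,t'\rangle t$, where $t,t'$ are sections of the same bundle.
\end{enumerate}
Under weak convergence they are bounded in every $L^r$ and converge almost everywhere, because almost every track misses the bubble points. The natural sections of $E$ span a parallel subbundle $E_\Phi$. For~\eqref{one}, it is the smallest parallel subbundle containing $\Phi$.

A \emph{natural function} is a smooth function of $\zeta$ and of finitely many integrals of polynomials in inner products of natural sections. Natural sections $s,s'$ give sections of the targets of the equations: $\theta\otimes s$ for the Dirac equations, and $\theta\otimes(ss'^*+s's^*)_0$ or $\theta\operatorname{Re}\langle s,s'\rangle$ for the curvature equations, with $\theta$ a smooth spinor or form. For the last equation we use constants. A \emph{natural perturbation} is a finite combination of these, which is uniformly bounded in $C^0$, and whose coefficients are smooth functions of finitely many natural functions and pointwise inner products. Any combination can be made bounded by a pointwise radial truncation.

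Natural perturbations are gauge equivariant and continuous into $L^r$ under weak convergence. They are smooth from $C^0$ to $C^0$, so they change the linearized equations by compact operators. For~\eqref{one} they depend only on $\zeta$ and the restriction of $(A,\Phi)$ to $E_\Phi$, and the connection on $E_\Phi^\perp$ remains projectively anti-self-dual.

Call a configuration \emph{free} if $E_\Phi=E$ and, in the case of~\eqref{two}, $\Psi\ne0$. Its stabilizer is then trivial, and the values of natural perturbations at it are dense in the $L^6$ target.

\begin{lemma}\label{free}
Suppose that, for some natural perturbation, all solutions of positive level are free and have negative formal dimension. Then they can be removed by a further natural perturbation which vanishes at all configurations that are not free.
\end{lemma}
\begin{proof}
The natural functions $\int\det(\sum s_js_j^*)$, multiplied by $\|\Psi\|^2$ for~\eqref{two}, have the non-free configurations as their common zeros. Multiplying by them, we may use only perturbations with the required vanishing. Let $l>0$ be the largest level with solutions. By Lemma~\ref{compact} and elliptic estimates, its solution set is compact in $L^6_1$, so finitely many perturbations span all the cokernels there. A small generic combination of them removes this level, by Sard's theorem, and creates no solutions of larger level, by Lemma~\ref{compact}. Now induct downwards on $l$.
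\end{proof}

Call a configuration \emph{abelian} if $\rk E_\Phi=1$ and, in the case of~\eqref{two}, $\Psi\neq0$. In the latter case $\Psi$ lies in $E_\Phi\otimes\Lambda$ or in $E_\Phi^\perp\otimes\Lambda$, because of operation (3). An abelian solution thus gives $n=1$ or $2$ pairs $(B_i,\phi_i)$, in $\spinc$ structures $\kappa_i$, with
\begin{equation}\label{abelian}
F_{B_i}^+=\sum_jC_{ij}\,\mu(\phi_j)+\eta_i,\qquad D_{B_i}\phi_i=0 .
\end{equation}
The $\eta_i$ are fixed forms, and the matrix $C$ is $1-1/N$ or $\frac12\left(\begin{smallmatrix}1&\pm1\\ \pm1&3\end{smallmatrix}\right)$. We call $(\kappa_i,C)$ the \emph{type} of the configuration.

Assume that~\eqref{abelian} has no solution with some $\phi_i=0$. Deform $C$ to the identity through positive definite matrices. Such solutions can appear only on a set of parameters $(C,\eta_i)$ of codimension $b^+\ge2$, which a generic path avoids. So the homology class of the moduli space of~\eqref{abelian} is the product of the classes of the \sw\ moduli spaces of the $\kappa_i$. We call $\kappa$ \emph{basic} if its moduli space is nonzero in the rational homology of the space of irreducible configurations. The set of basic classes is finite and symmetric under $\kappa\mapsto-\kappa$.

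\begin{proposition}\label{remove}
Suppose that for no type does~\eqref{abelian} have a solution with some $\phi_i=0$. Then for suitable $m$ there is a natural perturbation, vanishing when $\Phi$ or $\Psi$ is small in $L^2$, such that all the classes $\kappa_i$ of every abelian solution are basic.
\end{proposition}
\begin{proof}
By the bounds in Lemma~\ref{compact}, finitely many types occur among the solutions. Fix one which includes a class that is not basic. We first perturb~\eqref{abelian} alone, together with $\zeta^m=0$.

In Coulomb gauge, \eqref{abelian} is a $\U(1)^n$-equivariant map $\ell+c$ between bundles of Banach spaces over the torus $\Pic(X)^n$. Here $\ell$ is linear and Fredholm, and $c$ has order zero. Choose $R$ greater than the $C^0$ norm of every solution. Let $O$ be the set where all components have $C^0$ norm less than $R$ and all $\phi_i\ne0$. As in~\cite{BF}, choose equivariant finite rank operators $P_\nu$ converging strongly to the identity of $L^6$, with values in finite rank bundles $H_\nu$ of smooth sections transverse to $\ell$. Zeros of $\ell+c+t_\nu(P_\nu c-c)$ with $t_\nu\in[0,1]$ and norm at most $R$ are bounded in $L^6_1$, and subconverge in $C^0$ to solutions as $\nu\to\infty$. Fix $\nu$ so large that these zeros form a compact subset $Z$ of $O$.

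The map $\ell+P_\nu c$ gives a section, with compact zero set, of an oriented bundle over the manifold $Y=(O\cap\ell^{-1}H_\nu)/\U(1)^n$. This manifold is homotopy equivalent to a bundle over $\Pic(X)^n$ whose fibre is a product of projective spaces of large dimension. Its homology therefore injects, in the relevant degree, into that of the irreducible configurations. So the Euler class of the section vanishes in $H_c^*(Y;\Q)$.

Since the stable stems of positive degree are finite, the Euler class in twisted stable cohomotopy with compact supports is killed by some $m$. Taking the product with $\zeta^m$ multiplies that class by $m$. For large $\nu$ we are in the stable range, where this class is the only obstruction to removing the zeros~\cite[Part II, \S4]{CJ}. Hence adding a compactly supported section $g$ over $Y\times\C$ removes all zeros.

Choose cutoff functions $\beta,\beta'$ of the norms of the components as follows. Both equal $1$ on $Z$ and on the support of $g$. The function $\beta$ is supported in $O$ and vanishes when some $\phi_i$ is small in $L^2$, and $\beta=1$ on the support of $\beta'$. Put
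\[
\mathfrak p=\beta(P_\nu c-c)+\beta'\,g\circ\mathrm{pr},
\]
where $\mathrm{pr}$ is the $L^2$ projection to $\ell^{-1}H_\nu$. The equations perturbed by $\mathfrak p$ have no solution, because one with $\beta=1$ would lie over $Y$, and one with $\beta<1$ would lie in $Z$. We do this for each of the finitely many types in question, with a common $m$, and set $\mathfrak p=0$ on all other types. Then $\mathfrak p$ is $C^0$-continuous, is bounded by some $R'$ as a perturbation of the full system, and vanishes when some $\|\phi_i\|\le2\delta$, for a suitable $\delta>0$.

It remains to approximate $\mathfrak p$. Consider the abelian configurations with all $\|\phi_i\|\ge\delta$ which solve the full system up to an error at most $2R'$. Their data $(B_i,\phi_i,\zeta)$ are of finitely many types and lie in a $C^0$-compact set $\KK$ modulo gauge. The inner products of natural sections determine the type, the parallel transport and the spinors up to gauge. So natural functions separate the points of $\KK$ and provide partitions of unity on it. At each point of $\KK$ the natural sections of the relevant line bundles have no common zero, so a natural perturbation approximates $\mathfrak p$ in $C^0$ near that point. After patching, truncating and cutting off, we obtain natural perturbations $\mathfrak p_j$ which are bounded by $2R'$, vanish when a spinor has norm at most $\delta$, and converge to $\mathfrak p$ uniformly on $\KK$.

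If each $\mathfrak p_j$ had an abelian solution with a class that is not basic, then so would $\mathfrak p$, by Lemma~\ref{compact}. We have excluded this.
\end{proof}

Next we fix orientations. An \emph{orientation system} assigns an orientation $o(\g)$ of $\det(d_A^*\oplus d_A^+)$ to each real orthogonal bundle $\g$ with connection. We require it to be continuous in the connection, invariant under isomorphisms, multiplicative under direct sums, and equal to $(-1)^{\ch_2(\g)}$ times the complex orientation when $\g$ is complex. One such system exists. Indeed the positive spin bundle of $X$ has $c_2=0$ and is trivial, which identifies the symbol of $d_A^*\oplus d_A^+$ with that of a Dirac operator, and the latter is complex linear. For complex $\g$, the two complex structures are opposite on a summand of index $\pm\ch_2(\g)$. An orientation system orients all our moduli spaces, with $o(\R)$ as the homology orientation. Sections 2--4 hold for any system.

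\begin{lemma}\label{localize}
Suppose that all solutions of a naturally perturbed system have level zero. Suppose that those which are not free have stabilizer $\U(1)$, acting with weight one on the moving part of the deformation complex. Let $[Z_i]$ be the virtual classes of the loci of such solutions, and $\NN_i$ the index bundles of the moving parts. Then for every gauge-equivariant rational cohomology class $\alpha$,
\[
\sum_i\pm\Res_{x=0}\,\bigl\langle\alpha/\Eul(\NN_i),[Z_i]\bigr\rangle=0 .
\]
Here $x$ is the equivariant parameter of the stabilizer. The signs compare the orientation of the whole problem with those of $Z_i$ and $\NN_i$.
\end{lemma}
\begin{proof}
The solution set is compact, so we may use arbitrary small equivariant perturbations of finite rank. First make the $Z_i$ regular. Near $Z_i$ the equations reduce to an equivariant map between complex bundles $V_i\to V_i'$ over $Z_i$, with $V_i-V_i'=\NN_i$. Cut out small disc bundles and perturb what remains. We get a compact oriented manifold whose boundary consists of zero sets of sections of $V_i'$ over $S(V_i)/\U(1)$. The integral of $\alpha$ over the boundary vanishes, and integration over the projective fibres gives the formula.
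\end{proof}

\section{The basic classes}
In this section we show that the basic classes span an isotropic subspace. The simple type theorem of He, Li and Wang~\cite{HLW} concerns the invariants defined by powers of the point class. We must also exclude invariants defined with classes from $H_1(X)$, and this is where (A) is used. The argument combines localization on cyclic covers, as in~\cite{Nakamura}, with a Steenrod operation, as in~\cite{KKNY}.

\begin{proposition}\label{isotropic}
If $X$ satisfies {\rm(A)}, then $\kappa\cdot\kappa'=0$ for all basic classes $\kappa,\kappa'$.
\end{proposition}
\begin{proof}
We first show that a \sw\ moduli space $Z$ of dimension $2n>0$ is rationally null-homologous. In this part we allow torsion in $H_1$. The index of the Dirac operator is $n$. Let $x$ be the point class. For a subtorus $T\subset\Pic(X)$ of even codimension $r\le2n$, let $Z_T$ be the part of $Z$ over a generic translate of $T$, and put $k=n-r/2$ and $\nu(T)=\langle x^k,[Z_T]\rangle$. We must show that all the $\nu(T)$ vanish.

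The characters with $H^1(X;\C_\chi)\ne0$ are zeros of a nonzero Laurent polynomial, by (A). Take a primitive class $a\in H^1(X;\Z)$ outside a certain finite union of hyperplanes, and let $\chi=\exp(2\pi ia/p)$ with $p$ a large prime. Then $H^1(X;\C_{\chi^j})=0$ for $0<j<p$, and $H^+(X;\C_{\chi^j})=0$ by the index theorem. For the corresponding cover $\hat X$ we have $\Pic(\hat X)=\Pic(X)/\langle\chi\rangle$, and the irreducible configurations on $\hat X$ fixed by $\Z/p$ are exactly the pullbacks from $X$.

We apply the localization theorem, with coefficients in $\F_p$, to the Euler class of an equivariant finite-dimensional reduction on $\hat X$. Let $u$ generate $H^2(B\Z/p)$. The normal index bundle is the sum of $p-1$ copies of the Dirac index bundle, with weights $1,\dots,p-1$. Since $\prod_{j\ne0}(y+ju)=y^{p-1}-u^{p-1}$ and $p$ is large, its Euler class on $Z$ is $\pm u^{(p-1)n}$. The sum of the universal line bundles at the points of one orbit in $\hat X$ has an equivariant Euler class $\hat x$. It lifts $x^p$, and restricts to $-xu^{p-1}$ on $Z$.

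Suppose that $a$ is tangent to $T$. The fixed locus over the image of $T$ is $Z_T$, so the equivariant integral of $\hat x^k$ there is
\begin{equation}\label{modp}
\pm\nu(T)\,u^{(p-1)(k-n)} .
\end{equation}
An equivariant integral contains no negative powers of $u$. So if $r>0$, then $\nu(T)$ is divisible by all large $p$ and vanishes. The subtori which admit such an $a$ span the rational homology of $\Pic(X)$ in positive degrees, so this settles $0<r<b_1$.

Suppose that $T$ is a point, so that $r=b_1\ge4$. Over a point of $\Pic(\hat X)$ the residual symmetry group is $\U(1)\times\Z/p$, and $x$ itself has an equivariant lift. There are $p$ fixed loci, one over each translate $\chi^jT$, and the lift restricts to $x+ju$ on them. The integral of $x^{p-1}\hat x^k$ is therefore $\pm\nu(T)u^{(p-1)(k+1-n)}$. The exponent is negative, so again $\nu(T)=0$.

Finally let $r=0$. The cover $\hat X$ satisfies (A), so by the cases already treated its moduli space $\hat Z$ pairs to zero with every multiple of a class of positive degree from $\Pic(\hat X)$. The stable tangent bundle of $\hat Z$ is the Dirac index bundle, of rank $pn$, twisted by the line bundle with first Chern class $x$. Its first Wu class mod $p$, the sum of the $(p-1)$st powers of its Chern roots, is $pn\,x^{p-1}=0$ modulo such multiples. Hence
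\[
0=\langle P^1(x^{pn-p+1}),[\hat Z]\rangle=\langle x^{pn},[\hat Z]\rangle\pmod p .
\]
By~\eqref{modp} the right side is $\pm\nu(T)$. We conclude that every basic class has square zero.

Now suppose that the proposition fails. By symmetry, the maximum $d$ of $\kappa\cdot\kappa'$ over pairs of basic classes is positive. Among the pairs attaining it choose $(\kappa_1,\kappa_2)$ so that $s=\kappa_1+\kappa_2$ is an extreme point of the set of their sums. Put $\lambda=ts-\kappa_1$, with the integer $t$ so large that $\lambda$ is not a difference of basic classes. Consider~\eqref{two} with untwisted $W^\pm$, with $\Lambda=[\lambda]$, and with $E=[\kappa_1]\oplus[\kappa_2-\lambda]$.

For large $T$, and any value of $c_2(E)$, there are no solutions with $\Psi=0$, by the equation for $F_B^+$, and none with $\Phi=0$, by Lemma~\ref{large}. So Proposition~\ref{remove} applies. After that perturbation, a solution which is not free is abelian, with basic classes $e_1,e_2$. The spinors cannot lie in the same line, since then $e_2-e_1=\lambda$. So the bundle splits as $[e_1]\oplus[e_2-\lambda]$ with $e_1+e_2=s$. It follows that $e_i\cdot s=d$, and that the level is
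\[
(\kappa_2-e_2)\cdot\lambda=\kappa_1\cdot e_2-d\le0 .
\]
Thus the level is zero and $\kappa_1\cdot e_2=d$, which also gives $e_1\cdot\kappa_2=d$. As $s$ is the midpoint of $\kappa_1+e_2$ and $e_1+\kappa_2$, we must have $e_i=\kappa_i$.

At these solutions the moving part consists of the two remaining components of the spinors and the off-diagonal part of the connection. All have weight one after conjugating where necessary. Its complex index is
\[
\tfrac12(\kappa_2-\lambda)^2+\tfrac12(\kappa_1+\lambda)^2-(\kappa_1-\kappa_2+\lambda)^2=d .
\]
Adjoin $d-1$ equations, initially $0=0$, with values in the representation of the gauge group on $\C$ given by the determinant on $E$. This representation has weight one for the stabilizer. We allow the new equations to be perturbed by the integrals $\int\langle s_1\wedge s_2,\theta\rangle$, where $s_1,s_2$ are natural sections and $\theta\in\Gamma(\det E)$. At a free configuration these do not all vanish, so Lemma~\ref{free} remains valid. The moving part now has index one. Raising the level by one lowers the instanton dimension by $8$ and raises each real Dirac index by $2$, so the free solutions of level $l$ have formal dimension $1-4l$. Lemmas~\ref{free} and~\ref{localize}, with $\alpha=1$, give $m\SW_X(\kappa_1)\SW_X(\kappa_2)=0$. This is a contradiction.
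\end{proof}

\section{The cobordism in large rank}
Let $\E$ denote the rational universal bundle over $\MM(N,w)\times X$, normalized so that $c_1(\E)$ is the pullback of $w$. We write $\E e^x$ for its formal twist by a line bundle with first Chern class $x$, and $\langle\cdot\rangle_{N,w}$ for evaluation on the fundamental class. The evaluation is zero if $w^2<0$. A \emph{tautological class} $\alpha(U)$ of a family $U$ of bundles on $X$ is a polynomial in the slant products $\ch_i(U)/\gamma$, $\gamma\in H_*(X;\Q)$. The Dirac index bundle has $\ch\Ind(U)=\ch(U)/[X]$, so its Chern classes are tautological. For $L\in K(X)$ put
\[
R_L(x)=1/\Eul\bigl(\Ind(\E\otimes L^*)e^x\bigr)=x^{-r}\sum_{i\ge0}c_i\bigl(-\Ind(\E\otimes L^*)\bigr)x^{-i},
\]
where $r$ is the rank of the index bundle. The following formula has the shape of Mochizuki's formula for algebraic surfaces~\cite{Mochizuki}, without any terms from Hilbert schemes of points.

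\begin{proposition}\label{residue}
Suppose that $X$ satisfies {\rm(A)}. Let $f,v\in H^2(X;\Z)$, where $f^2=0$ and $f$ is orthogonal to all basic classes. Let $N$ be sufficiently large. Assume that $v$ is coprime to $N$, and that $v-f-\kappa$ is coprime to $N-1$ for each basic $\kappa$ with $(v-f-\kappa)^2\ge0$. Then for every tautological class $\alpha$ the Laurent polynomial
\[
\bigl\langle\alpha(\E e^x)R_{[f]}(x)\bigr\rangle_{N,v}
+\sum_\kappa\epsilon_\kappa\SW_X(\kappa)\bigl\langle\alpha([f+\kappa]+\E e^x)R_{[f]-2[f+\kappa]}(x)\bigr\rangle_{N-1,\,v-f-\kappa}
\]
has residue zero. The sign $\epsilon_\kappa$ depends only on $N$ and $(f+\kappa)\cdot v$.
\end{proposition}
\begin{proof}
Consider~\eqref{one} on the bundle with $c_1=v$ and $\ch_2=0$, with the spin bundles twisted by $[-f]$. Since $v/N$ is not integral, \eqref{abelian} has no solution with $\phi=0$. Apply Proposition~\ref{remove}.

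We first list the solutions with $\rk E_\Phi\le1$. If $\Phi=0$, the instanton number $v^2/2N-l$ is nonnegative, so $l=0$ and the solution lies in $\MM(N,v)$. If $\rk E_\Phi=1$, then $E_\Phi=[f+\kappa]$ with $\kappa$ basic. By Proposition~\ref{isotropic} we have $(f+\kappa)^2=0$, so $E_\Phi^\perp$ has instanton number $(v-f-\kappa)^2/2(N-1)-l$. Again $l=0$, and $(v-f-\kappa)^2\ge0$. In both cases the connection on $E_\Phi^\perp$ is irreducible, by coprimality.

Next we remove the solutions with $\rk E_\Phi=k$, for $k=2,\dots,N-1$ in turn, without changing the equations where $\rk E_\Phi<k$. Let $\Sigma$ be the set of triples $(\xi,\Pi,t)$ with the following properties: $\xi$ is a configuration, $\Pi$ is a parallel orthogonal projection of rank $k$ with $\Pi\Phi=\Phi$, $t\in[0,T]$, and $\xi$ solves the current equations with $t\eta\otimes\Pi_0$ added to $\mu(\Phi)_0$. By Lemma~\ref{compact}, $\Sigma$ is weakly compact. On $\im\Pi$ these equations have the form in Lemma~\ref{large}, with $\tau=1/k-1/N$ and with $kt$ in place of $T$. So we can choose $T$ such that $t<T$ on $\Sigma$.

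We claim that $E_\Phi=\im\Pi$ on $\Sigma$. Otherwise $\im\Pi\cap E_\Phi^\perp$ and $\ker\Pi$ are nonzero parallel subbundles whose self-dual curvatures are scalar and differ by $t\eta$. The choice of $\eta$ forces $t=0$. Then $\xi$ solves the current equations with $\rk E_\Phi<k$, hence with $\rk E_\Phi\le1$, and $E_\Phi^\perp$ is reducible. This is impossible.

Let $s_1,s_2,\dots$ be the natural sections obtained from countable dense sets of isotopies and of sections of $(W^+)^*$. They span $E_\Phi$ for every configuration. Put
\[
K_\nu=\nu\sum_{j\le\nu}s_js_j^*,\qquad \Pi_\nu=K_\nu(1+K_\nu)^{-1}.
\]
Then $\Pi_\nu$ increases pointwise to the projection onto $E_\Phi$. The natural functions $\int\tr\bigwedge^kK_\nu$ increase with $\nu$ and vanish where $\rk E_\Phi<k$. By the claim and compactness, one of them has a positive lower bound on $\Sigma$. So there is a natural function $\beta$ with values in $[0,T]$ which equals $T$ on $\Sigma$ and vanishes where $\rk E_\Phi<k$. We add the natural perturbation $\beta\,\eta\otimes(\Pi_\nu)_0$.

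Suppose that for infinitely many $\nu$ there is still a solution $\xi_\nu$ with $\rk E_\Phi=k$. Pass to a weak limit $\xi$, let $\Pi$ be the limit of the projections onto $E_\Phi(\xi_\nu)$, and put $t=\beta(\xi)$. If $t>0$, then $E_\Phi(\xi)=\im\Pi$. For $\nu\ge j$, the operator $\Pi_\nu(\xi_\nu)$ lies between $\Pi_j(\xi_\nu)$ and the projection onto $E_\Phi(\xi_\nu)$, so it converges to $\Pi$ in $L^1$. If $t=0$, the added term tends to zero. In both cases $(\xi,\Pi,t)\in\Sigma$, and then $t=\beta(\xi)=T$. This contradiction completes the induction.

All solutions of positive level are now free. Their formal dimension is $2v^2-2f\cdot v-1-(4N-2)l$, which is negative for large $N$. We remove them by Lemma~\ref{free}, and apply Lemma~\ref{localize} to $\alpha$ of the equivariant universal bundle.

The locus $\Phi=0$ has virtual class $m[\MM(N,v)]$ and normal index bundle $\Ind(\E\otimes[f]^*)e^x$. The locus belonging to $\kappa$ has virtual class $m\SW_X(\kappa)[\MM(N-1,v-f-\kappa)]$, since a bounded perturbation supported away from $\phi=0$ does not change the count for~\eqref{abelian}. Its stabilizer acts by scalars on $E_\Phi^\perp$, and the universal bundle restricts to $[f+\kappa]+\E e^x$. The moving part consists of the Dirac operator on $E_\Phi^\perp\otimes[f]^*$ and the operator $d_A^*\oplus d_A^+$ on $H=E_\Phi^\perp\otimes[f+\kappa]^*$. The index bundle of the latter is $-2\Ind(H)$, because the positive spin bundle is trivial of rank two. Dividing by $m$ gives the formula. The signs come from the splitting $\su(E)=\su(E_\Phi^\perp)\oplus\R\oplus H$, in which $\ch_2(H)=-(f+\kappa)\cdot v$.
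\end{proof}

\section{Instantons of small energy}
Let $h\colon X'\to X$ be as in Theorem~\ref{general}, and use it to identify the homology of the two manifolds.

\begin{proposition}\label{invariance}
Given an orientation system on $X$, there are an orientation system on $X'$ and a number $\varepsilon>0$ with the following property. If $w$ is coprime to $N$ and $w^2<\varepsilon N$, then $\langle\alpha(\E)\rangle_{N,w}$ is the same for $X$ and $X'$, for every tautological class $\alpha$.
\end{proposition}

We compare the two manifolds after stabilization. Let $Q=\#_k\,S^2\times S^2$, $V=X\#Q$ and $V'=X'\#Q$, with collapsing maps $c\colon V\to X$ and $c'\colon V'\to X'$. Let $\pi\colon\widetilde V\to V$ be the universal cover.

\begin{lemma}\label{stable}
For some $k$ there is a diffeomorphism $V'\cong V$ under which $c\simeq hc'$, and there is a path of $k$-tuples $\tau_1(t),\dots,\tau_k(t)$ of compactly supported closed $2$-forms on $\widetilde V$, such that:
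\begin{enumerate}
\item up to sign, the $\tau_i(0)$ and $\tau_i(1)$ are Thom forms of lifts of the diagonal spheres of the summands of $V$ and $V'$ respectively;
\item the classes of the $\pi_*\tau_i(t)$ lie in $H^2(Q;\R)\subset H^2(V;\R)$;
\item the equivariant intersection matrix of the $\tau_i(t)$ is $\mathrm{diag}(2,\dots,2,\lambda_t(\gamma))$, where $\gamma\in\pi_1(V)$ and $\lambda_t$ is a path of real Laurent polynomials which are positive on the unit circle.
\end{enumerate}
\end{lemma}
\begin{proof}
For some $k$ there is a homeomorphism $V'\to V$ which covers $h$ up to homotopy and matches the homotopy classes of the standard spheres. This is clear if $h$ is a homeomorphism. In general it holds because a topological $s$-cobordism becomes a product after summing with copies of $S^2\times S^2\times I$ along arcs~\cite{Quinn},~\cite[\S9.1]{FQ}.

The Casson-Sullivan invariant of this homeomorphism is dual to a loop $\gamma$ in $X$. Stabilize once more inside a tubular neighborhood of $\gamma$, which becomes $P=(S^1\times D^3)\#(S^2\times S^2)$. There is a self-homeomorphism $G$ of $P$, fixed on the boundary, with nonzero Casson-Sullivan invariant~\cite[Theorem 1.1]{Galvin}. Since $S^1\times D^3$ is aspherical, composing with $G$ preserves the relation $c\simeq hc'$. The composite has zero invariant, so after further stabilization it is pseudo-isotopic to a diffeomorphism~\cite[\S8.6]{FQ}.

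Only the spheres in $P$ have changed their classes. The map $G$ acts as an isometry of $\pi_2(P)=\Z[z^{\pm1}]^2$. It sends the diagonal $S$ to $aS+bS^-$, where $S^-$ is the antidiagonal and $a,b$ are real Laurent polynomials with $|a|^2-|b|^2=1$ on the unit circle. Shrink $b$ to zero. Then deform $a$ to $\pm z^n$ by moving its roots radially to $0$ or $\infty$. The self-intersection stays positive on the unit circle. Represent this path by the corresponding combinations of Thom forms, and join one end to the Thom forms from $V'$ by a linear path of cohomologous forms.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{invariance}]
Let $E$ be the pullback to $V$ of the bundle defining $\MM(N,w)$, and let $F$ denote the trace-free curvature of a connection $A$ on it. We use the norm $|\xi|^2=-\tr\xi^2$ on $\su(N)$, for which $|[\xi,\xi']|\le2|\xi||\xi'|$ in every rank.

Fix a base point $z_0\in\widetilde V$. An element $y_i\in\su(E_{z_0})$ extends to a section $\tilde y_i$ over a compact set containing the support of $\tau_i$: transport it along finitely many smooth families of paths from $z_0$, and average with a partition of unity. For $y=(y_1,\dots,y_k)$ consider the equation
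\begin{equation}\label{modified}
\bigl(F-\sigma_A(y)\bigr)^+=0,\qquad \sigma_A(y)=\sum_i\pi_*(\tau_i\otimes\tilde y_i),
\end{equation}
in the unknowns $(A,y)$. It is Fredholm modulo gauge, of index $2w^2$.

We vary the data in a family with three parts. In the first part the forms are the $\tau_i(0)$, and the metric has a neck of arbitrary length between $X$ and $Q$. The paths which end in the support of $\tau_i(0)$ follow a common initial path and then stay in one lift of the punctured $Q$. The initial path can be absorbed into $y_i$, so that $\sigma_A$ depends only on $A$ over $Q$. The third part is defined in the same way from $V'$. The middle part is a compact family joining the other two, with the forms $\tau_i(t)$, a path of metrics, and a convex combination of the extension rules.

\emph{An estimate independent of the rank.} Put $\EE=\|F\|_{L^2}+|y|$. We claim that there are constants $\EE_0,C$, independent of $N$, $w$ and the member of the family, such that every solution with $\EE\le\EE_0$ satisfies
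\begin{equation}\label{gap}
\EE^2\le Cw^2/N .
\end{equation}
Choose a compact connected set $\Omega\subset\widetilde V$ containing all the supports and paths that occur, and a larger one in which the loops of $\Omega$ contract. In the first and third parts we use the punctured $Q$ instead, so the neck plays no role.

Cover the larger set by finitely many balls. We have $\|F\|_{L^2}\le\EE$ and $|F^+|\le C\EE$. For small $\EE$, Uhlenbeck's theorem and interior estimates give a gauge for the $\PU(N)$ bundle on each ball in which the connection form is at most $C\EE$ in $C^0$. The constants are independent of $N$, since the proofs use only the bound on the bracket and linear estimates for functions with values in a Hilbert space. The transition functions are within $C\EE$ of constants, in the bi-invariant metric. Normalize these constants along a maximal tree of the nerve. Each remaining loop over $\Omega$ is filled by a bounded number of triangles, so the transition functions over $\Omega$ are within $C\EE$ of the identity. Patching as in~\cite[\S4.4]{DK} gives one gauge over $\Omega$, with connection form $a$ satisfying $|a|\le C\EE$.

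In this gauge $F=da+a\wedge a$ and $\tilde y_i=y_i+O(\EE^2)$. Write $q(\cdot,\cdot)$ for the wedge pairing on $\su(E)$-valued $2$-forms over $V$, and $\sigma=\sigma_A(y)$. Since the $\tau_i$ are closed, $q(F,\sigma)=O(\EE^3)$. If $\rho$ is the adjoint holonomy along a fixed loop representing $\gamma$, then Lemma~\ref{stable}(3) gives
\[
q(\sigma,\sigma)=2\sum_{i<k}|y_i|^2+\langle y_k,\lambda_t(\rho)y_k\rangle+O(\EE^3)\ge C^{-1}|y|^2-C\EE^3 ,
\]
because $\rho$ is orthogonal. The form $F-\sigma$ is anti-self-dual, so
\[
\|F-\sigma\|^2+q(\sigma,\sigma)=-q(F,F)+2q(F,\sigma)=4\pi^2w^2/N+O(\EE^3).
\]
This proves~\eqref{gap} once $\EE_0$ is small.

Choose $\varepsilon$ with $C\varepsilon<\EE_0^2/2$. Call a solution \emph{small} if $\EE\le\EE_0$. Small solutions stay away from $\EE=\EE_0$ and have too little energy to bubble. So they form a compact and open part of the solution set over each compact interval of parameters.

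\emph{The ends of the family.} On the closed manifold $Q$, with the trivial bundle, the same estimate shows that the only small solution of~\eqref{modified} is the product connection with $y=0$. The diagonal spheres span a maximal positive subspace of $H^2(Q)$, so $y\mapsto\sigma(y)^+$ projects isomorphically onto $H^+(Q)\otimes\su(N)$. Hence this solution is unobstructed, has no deformations, and is fixed by all constant gauge transformations. As the neck lengthens, small solutions on $V$ converge to it on $Q$ and to points of $\MM(N,w)$ on $X$, without loss of energy.

Fix $N$, and make $\MM(N,w)$ regular by a small holonomy perturbation supported away from the neck. We are now in the unobstructed case of the connected sum construction of~\cite[\S7.2]{DK}, with $\sigma$ as the finite-dimensional term which fills the cokernel on $Q$, and with no gluing parameter. So for a long neck the small solutions form a copy of $\MM(N,w)$, by a map homotopic to $c^*$. The other end of the family gives the moduli space of $X'$ in the same way.

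\emph{Reducibles.} Suppose that a solution splits as $E_1\oplus E_2$. Pair~\eqref{modified} with the trace-free part of the parallel projection onto $E_1$. We find that the class
\[
Nc_1(E_1)-(\rk E_1)c^*w-\sum_ir_i[\pi_*\tau_i]
\]
is anti-self-dual for some real numbers $r_i$. Its component in $H^2(X;\R)$ is nonzero, by coprimality and Lemma~\ref{stable}(2). For a nonzero class, being anti-self-dual is a condition of codimension $b^+(X)+k$ on the metric~\cite[\S4.3]{DK}, and we have only $k+1$ parameters. There are no small reducible solutions for long necks. A small change in the rest of the path of metrics therefore removes them all, and preserves~\eqref{gap}.

After a small perturbation, the small solutions thus give a compact cobordism between the moduli spaces of $X$ and $X'$. The tautological classes extend over it. To extend $\ch_i(\E)/\gamma$, we take the slant product with the Poincar\'e dual of $c^*\mathrm{PD}(\gamma)$; since $c\simeq hc'$, this restricts correctly at both ends.

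\emph{Orientations.} The linear operator $(a,y)\mapsto(d_A^*a,\,d_A^+a-\sigma_A(y)^+)$ is defined and Fredholm, throughout the family, for every connection on every orthogonal bundle $c^*\g$. Excision at the two ends~\cite[\S7.1]{DK} and deformation along the family identify the determinant line of $\g$ on $X$ with that of $h^*\g$ on $X'$. These identifications respect isomorphisms, direct sums and complex orientations. So they carry the orientation system of $X$ to one on $X'$, for which all the cobordisms above are oriented.
\end{proof}

\section{Completion of the argument}
We now prove Theorem~\ref{general}. Condition (A) passes to $X'$. Give $X'$ the orientation system of Proposition~\ref{invariance}. Then the relations of Proposition~\ref{residue}, for $X$ and for $X'$, involve the same evaluations $\langle\cdot\rangle_{N,w}$ and the same signs. Let $S,S'$ be the sets of basic classes, and $I,I'$ their rational spans. Both spans are isotropic.

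We note two elementary facts. First, the intersection form is hyperbolic of rank at least four, so there are integral classes $w$ with $w^2=0$ outside any finite union of hyperplanes. Second, if $w$ is primitive and $v_0$ is any integral class, there are arbitrarily large $j$ for which $v=jw+v_0$ is not divisible by $2$. Such a $v$ is coprime to $p+1$ for every prime $p$ congruent to $1$ modulo the divisibility of $v$.

\begin{lemma}\label{span}
$I+I'\ne H^2(X;\Q)$.
\end{lemma}
\begin{proof}
We apply the two families of relations in both orders and compare the results. Such commutators of residues are familiar from the vertex algebra formulation of wall-crossing~\cite{Joyce}.

If the lemma fails, then $H^2(X;\Q)=I\oplus I'$ with both summands nonzero. Choose a primitive class $w=i+i'$ of square zero, outside the hyperplanes of (F), which separates the points of $S$ and is not orthogonal to $I'$. Let $\kappa_0\in S$ maximize $\kappa\cdot w$; then $\kappa_0\cdot w>0$. Choose integral classes $f_1\in I'$ and $f\in I$ with
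\[
f\cdot w>f_1\cdot w>(\kappa_0-\kappa-\kappa')\cdot w\qquad\text{for all }\kappa\in S,\ \kappa'\in S'.
\]
In particular $f\cdot w>0$. Put $f'=f_1-ti'$, where $t$ is large and $ti'$ is integral. Since $i\cdot i'=0$, we have $f'\cdot w=f_1\cdot w$. Define
\[
\begin{aligned}
n_\kappa&=-(f+\kappa)\cdot f'=t(f+\kappa)\cdot w+O(1),\\
n'_{\kappa'}&=-(f'+\kappa')\cdot f=tf\cdot w+O(1).
\end{aligned}
\]
These are the Dirac indices of $[f+\kappa-f']$ and $[f'+\kappa'-f]$. Fix $t$ so large that $n_{\kappa_0}$ is positive and exceeds all the other $n_\kappa$ and all the $n'_{\kappa'}$.

Keeping $f,f'$ fixed, replace $w$ by a large multiple and put $v=w+f+\kappa_0$. We can arrange that $v$ is not divisible by $2$, that all the classes $v-f-\kappa$ and $v-f'-\kappa'$ are nonzero, and that
\begin{equation}\label{negative}
(v-f-\kappa-f'-\kappa')^2<0\qquad\text{for all }\kappa\in S,\ \kappa'\in S'.
\end{equation}
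Take a large prime $p$ with $v$ coprime to $N=p+1$, and put $b=(f+2\kappa_0-f')\cdot w-1\ge0$. With a parameter $u$ and with $y=x+u$, define
\begin{align*}
\omega_0&=(Nx)^b\,\langle R_{[f]}(x)R_{[f']}(y)\rangle_{N,v},\\
\omega_{1,\kappa}&=(px)^b\,u^{-n_\kappa}\,\langle R_{[f]-2[f+\kappa]}(x)R_{[f']}(y)\rangle_{p,\,v-f-\kappa},\\
\omega_{2,\kappa'}&=(px-u)^b(-u)^{-n'_{\kappa'}}\langle R_{[f]}(x)R_{[f']-2[f'+\kappa']}(y)\rangle_{p,\,v-f'-\kappa'} .
\end{align*}
These are rational functions of $x$, with finite poles only at $x=0$ and $y=0$. Put $\omega_1=\sum\epsilon_\kappa\SW_X(\kappa)\omega_{1,\kappa}$ and $\omega_2=\sum\epsilon_{\kappa'}\SW_{X'}(\kappa')\omega_{2,\kappa'}$, with the signs belonging to $(f,v,N)$ and $(f',v,N)$ respectively.

Apply Proposition~\ref{residue} to $(X,f,v,N)$, taking for $\alpha(U)$ each coefficient in the expansion of
\[
(c_1(U)/\pt)^b\big/\Eul\bigl(\Ind(U\otimes[f']^*)e^u\bigr)
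\]
in powers of $u^{-1}$. It says that $\omega_0+\omega_1$ has no residue at $x=0$. Next apply it to $(X',f',v,N)$, in the variable $y$, with
\[
(c_1(U)/\pt-Nu)^b\big/\Eul\bigl(\Ind(U\otimes[f]^*)e^{-u}\bigr).
\]
It says that $\omega_0+\omega_2$ has no residue at $y=0$.

The relation for $(X',f',v-f-\kappa,p)$ consists of its first term alone, by~\eqref{negative}. Expanding the factors of $\omega_{1,\kappa}$ other than $R_{[f']}(y)$ in the same way, we see that $\omega_{1,\kappa}$ has no residue at $y=0$. Likewise the relation for $(X,f,v-f'-\kappa',p)$ shows that $\omega_{2,\kappa'}$ has no residue at $x=0$. So $\omega_0+\omega_1+\omega_2$ has no residue at either finite pole, and hence none at infinity.

On the other hand, the formula for $R_L$ and the dimensions of the moduli spaces show that the degrees in $x$ of $\omega_0$, $\omega_{1,\kappa}$ and $\omega_{2,\kappa'}$ are at most
\[
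-1-n_{\kappa_0},\qquad -1+n_\kappa-n_{\kappa_0},\qquad -1+n'_{\kappa'}-n_{\kappa_0}.
\]
For example, the first bound is $b+(f+f')\cdot v-v^2$. So only $\omega_{1,\kappa_0}$ can have a residue at infinity. It is an evaluation on the zero-dimensional space $\MM(p,w)$, and its leading term is $p^bD_p(w)u^{-n_{\kappa_0}}x^{-1}$. Thus $\SW_X(\kappa_0)D_p(w)=0$, which contradicts (F).
\end{proof}

By the lemma there is a nonzero integral class $f$ of square zero orthogonal to $I+I'$. Indeed, if $I+I'$ is degenerate we take $f$ in its radical. Otherwise $I+I'$ is hyperbolic, and by Witt cancellation so is its nonzero orthogonal complement.

Suppose that $\delta=\SW_X-\SW_{X'}$ is not identically zero. Choose a primitive class $w$ of square zero, outside the hyperplanes of (F), which separates the points of $S\cup S'$ and has $f\cdot w\neq0$. Let $\kappa_0$ minimize $\kappa\cdot w$ on the support of $\delta$. Replace $f$ by a multiple so that $(f+2\kappa_0)\cdot w>0$. Then replace $w$ by a large multiple, and put $v=w+f+\kappa_0$. We can arrange that $v$ is not divisible by $2$, that $v-f-\kappa\ne0$ for all $\kappa\in S\cup S'$, and that
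\[
(v-f-\kappa)^2=2w\cdot(\kappa_0-\kappa)+(\kappa_0-\kappa)^2<0
\]
for every $\kappa\ne\kappa_0$ in the support of $\delta$.

Put $n=(f+2\kappa_0)\cdot w$, and take a large prime $p$ with $v$ coprime to $N=p+1$. Apply Proposition~\ref{residue} to both manifolds, with the same $f,v,N$ and with $\alpha(U)=(c_1(U)/\pt)^{n-1}$, and subtract. Every term cancels or vanishes, except the one belonging to $\kappa_0$. On $\MM(p,w)$ we have $\alpha=(px)^{n-1}$ and $R_{[f]-2[f+\kappa_0]}(x)=x^{-n}$. We are left with
\[
\delta(\kappa_0)\,p^{n-1}D_p(w)=0 .
\]
This contradicts (F), and Theorem~\ref{general} follows.\qed

\section{Homology tori and products}
It remains to verify (A) and (F) for the manifolds of Theorems~\ref{tori} and~\ref{products}. The formula conjectured by Mari\~no and Moore~\cite{MM} predicts the numbers $D_p(w)$ in terms of the \sw\ invariants. We need only know that they are nonzero, and this can be seen directly. For homology tori we use the action of $H^1(X;\F_p)$, as Ruberman and Saveliev~\cite{RSav} did for $p=2$.

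\begin{lemma}\label{flattori}
Let $X$ be a homology torus and $p$ an odd prime not dividing $\det(X)$. Then $H^1(X;\C_\chi)=0$ for every character $\chi$ of order $p$. If $w^2=0$ and $p$ does not divide $w$, then $D_p(w)\equiv\pm p^2\pmod{p^3}$.
\end{lemma}
\begin{proof}
The ring $H^*(X;\F_p)$ is the exterior algebra on $G=H^1(X;\F_p)$. Write $\chi=\exp(2\pi ia/p)$ with $a$ integral, and consider the cochain complex of $X$ with coefficients in $\F_p[[s]]$, twisted by $(1+s)^a$. It is a sum of free modules with zero differential and of two-term complexes given by multiplication by powers $s^j$. On $H^*(X;\F_p)$, cup product with $a$ is the differential contributed by the summands with $j=1$. Since that product is exact, only $j\le1$ occurs, and there are no free summands. Reducing modulo $s^p$, we find that the $p$-fold cover defined by $\chi$ has first Betti number $4$ over $\F_p$. Hence $H^1(X;\C_\chi)=0$.

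The group $G\cong\F_p^4$ acts on $\MM(p,w)$ by tensoring with flat line bundles. The action preserves orientations, and its orbits are the flat connections on the associated $\PU(p)$ bundle. The stabilizer $\Gamma$ of a point consists of the characters which occur in the flat bundle $\End E$, so $|\Gamma|\le p^2$. Equality holds exactly when $\End E=\bigoplus_{\chi\in\Gamma}\C_\chi$. The holonomy is then the Heisenberg subgroup $\F_p^2\subset\PU(p)$, and is given by a pair $a,b\in G$ with $a\cup b\equiv w$. Since $w$ is nonzero mod $p$ and has square zero, such a pair exists. It is unique up to $\SL_2(\F_p)$, which acts by conjugation in $\PU(p)$. So there is exactly one orbit of size $p^2$. It is regular by the first paragraph and the index theorem.

At any other point $|\Gamma|\le p$. The deformation complex splits under $\Gamma$ into complexes with flat coefficients, each of index zero. We can therefore make these solutions regular by an equivariant perturbation. We perturb first within the fixed loci, then in the normal directions at the finitely many resulting points, and finally on the free part. Each of the resulting orbits contributes a multiple of $p^3$.
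\end{proof}

Theorem~\ref{tori} follows from this lemma and Theorem~\ref{general}. For products the flat connections can be described completely, as in Kronheimer's calculation for knot complements~\cite{Kronheimer}.

\begin{lemma}\label{flatproducts}
If $M$ is as in Theorem~\ref{products}, then $X=S^1\times M$ satisfies {\rm(A)} and {\rm(F)}.
\end{lemma}
\begin{proof}
A flat bundle whose holonomy around $S^1$ is a scalar different from $1$ is acyclic. This gives (A).

Write a class of square zero as $w=d\theta\cup b+\mathrm{PD}(\gamma)$, where $b\in H^1(M;\Z)$ and $\gamma$ is a loop in $M$ with $b(\gamma)=0$. Outside finitely many hyperplanes, $b$ is nonzero and separates the exponents of $\Delta_M$. For a large prime $p$, the polynomial $\Delta_M$ is then nonzero at all nontrivial powers of $\chi=\exp(2\pi ib/p)$. Since $b_1(M)\ge2$, the polynomial $\Delta_M$ is the Reidemeister torsion of $M$~\cite{Turaev}, so these characters are acyclic.

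Consider a point of $\MM(p,w)$, and lift its holonomies to $\U(p)$. The commutator of the holonomy $H$ around $S^1$ with the holonomy of $g\in\pi_1(M)$ is $\chi(g)^{\pm1}$. So $H$ has $p$ distinct eigenvalues, whose ratios are $p$th roots of unity, and $\pi_1(M)$ permutes the eigenlines cyclically. Decompose $\su(E)$ under conjugation by $H$. The fixed part is $\bigoplus_{j=1}^{(p-1)/2}\C_{\chi^j}$. The rest is a sum of complex flat bundles with nontrivial scalar holonomy around $S^1$. Thus $\su(E)$ is an acyclic complex flat bundle, and every point of $\MM(p,w)$ is regular and has sign $+1$.

It remains to find one point. Let $\pi\colon S^1\times\hat M\to X$ be the cover defined by $\chi$, let $\hat\gamma$ be a lift of $\gamma$, and let $L$ be the line bundle with $c_1(L)=d\theta\cup(\pi^*b/p)+\mathrm{PD}(\hat\gamma)$. The real cohomology of the cover is pulled back from $X$, so $L$ has a connection whose curvature is a pullback. Then $\pi_*L$ is projectively flat, with $c_1=w$ and $\ch_2=w^2/2p=0$. Hence $D_p(w)>0$.
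\end{proof}

The invariants of the standard smooth structure on $S^1\times M$ have generating function $\pm\Delta_M$, in its symmetric normalization~\cite{MT},~\cite[\S5]{RS}. So Lemma~\ref{flatproducts} and Theorem~\ref{general} give the first part of Theorem~\ref{products}.

Now let $M$ be aspherical, and let $h\colon X'\to X=S^1\times M$ be a homotopy equivalence. After reflecting the circle we may assume that it preserves orientation. The Farrell-Jones conjecture holds for $\Z\times\pi_1(M)$~\cite{BFL}. Hence the Whitehead group vanishes, the surgery obstruction map is injective on the topological normal invariants of $X$, and it is surjective on those of $X\times I$ relative to the boundary. It follows that $h$ is normally bordant to the identity, by a bordism with zero surgery obstruction. Surgery on this $5$-dimensional bordism produces a topological $s$-cobordism, and Theorem~\ref{general} applies again. This completes the proof of Theorem~\ref{products}.

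For example, every closed smooth $4$-manifold homotopy equivalent to $T^2\times\Sigma_g$, $g\ge2$, has the \sw\ invariants of the product. Another family comes from knot surgery~\cite{FS} on three disjoint tori in $T^4$, as in~\cite[\S5]{RS}. These manifolds have determinant one and need not be products. By Theorem~\ref{tori}, the invariants of every smooth structure on one of them are given by the product of the Alexander polynomials of the three knots.

\begin{remark}
If $M$ has the homology of $T^3$, then $\Delta_M(1,1,1)=\pm\det(M)^2$, where $\det(M)$ is the triple cup product~\cite[Lemma 5.1]{RS}. So Theorem~\ref{products} applies whenever $\det(M)\ne0$. More generally, if $\Delta_M\neq0$, the sum of the \sw\ invariants of any smooth manifold homeomorphic to $S^1\times M$ is $\pm\det(M)^2$. A manifold homeomorphic to a product could violate the criterion of Ruberman and Strle only if the Alexander polynomial of the $3$-manifold factor vanished identically.
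\end{remark}

\end{document}
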